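# Schauder estimates of every order for arbitrary stable operators in strictly convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Dirichlet problem for the generator of an arbitrary symmetric stable process of order $2s$, whose kernel may be a singular measure. For these operators, solutions with smooth data were known to have only a limited number of derivatives, even inside the domain.

We prove that in smooth, strictly convex domains the sharp interior Schauder estimates hold at every order, and that $u/d^s$ is smooth up to the boundary when the data are smooth. No regularity of the kernel is needed. The second statement holds for every even, positive, homogeneous Fourier multiplier of order $2s$ which is merely continuous.

We also show that this property characterizes strictly convex domains.

## 1. Introduction

Differentiating a nonlocal equation at a point requires two pieces of information:

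- the data must be regular near the point;
- the contribution of the faraway values of the solution must be regular too.

For the fractional Laplacian, the second requirement is met by placing the derivatives on the kernel. Dipierro, Savin and Valdinoci [DSV] used a Taylor expansion of the kernel to define the operator on functions with polynomial growth, and to prove sharp Schauder estimates of every order. They suggested that the method could extend to general nonlocal operators. For regular kernels it does, and it is one of the tools in the higher order theory of boundaries and free boundaries of Abatangelo and Ros-Oton [AR].

A general stable operator, however, has no kernel to expand. Let $n\ge2$ and $s\in(0,1)$. By a *stable operator* we mean
$$
L=\int_{S^{n-1}}(-\partial_\theta^2)^s\,d\mu(\theta),\qquad (-\partial_\theta^2)^su(x)=c_s\int_0^\infty\frac{2u(x)-u(x+t\theta)-u(x-t\theta)}{t^{1+2s}}\,dt. \tag{1.1}
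$$
Here $(-\partial_\theta^2)^s$ has symbol $|\theta\cdot\xi|^{2s}$, and $\mu$ is any nonnegative measure such that, for some $\lambda>0$,
$$
\mu(S^{n-1})\le\frac1\lambda,\qquad \int_{S^{n-1}}|\theta\cdot\omega|^{2s}\,d\mu(\theta)\ge\lambda\quad\text{for all }\omega\in S^{n-1}. \tag{1.2}
$$
We consider the weak solution $u\in H^s(\mathbb R^n)$ of
$$
Lu=f\ \text{ in }\Omega,\qquad u=0\ \text{ in }\mathbb R^n\setminus\Omega, \tag{1.3}
$$
where $\Omega$ is bounded, connected and of class $C^\infty$. We denote by $d\in C^\infty(\overline\Omega)$ a function which is positive in $\Omega$ and equals the distance to $\partial\Omega$ near the boundary.

When $\mu$ has a smooth density and $f$ is smooth, Grubb [G] proved that $u/d^s\in C^\infty(\overline\Omega)$, building on work of Vishik, Eskin and Hörmander. For general $\mu$ this fails. Ros-Oton and Valdinoci [RV] found a smooth nonconvex domain and a smooth $f$ for which $u\notin C^{3s+\varepsilon}_{\rm loc}(\Omega)$ for any $\varepsilon>0$.

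Our aim is to show that the geometry of the domain can replace the regularity of the kernel. We call $\Omega$ *strictly convex* if it is convex and all the principal curvatures of $\partial\Omega$ are positive.

The ball gives a first hint. On each of its chords, $(1-|x|^2)_+^s$ is the one-dimensional torsion function up to a fixed factor. Hence $L(1-|x|^2)^s_+$ is constant in the ball, whatever $\mu$ is. Such identities are special to ellipsoids, but the regularity that they suggest is not.

**Theorem 1.1** (Schauder estimates of every order). *Let $\Omega$ be strictly convex and let $L$ satisfy (1.1) and (1.2). Let $\gamma>0$ with $\gamma\notin\mathbb N$, let $f\in C^\gamma(\overline\Omega)$, and let $u$ solve (1.3). Then*
$$
\|u\|_{C^{\gamma+2s}(\Omega')}\le C\,\|f\|_{C^\gamma(\overline\Omega)}\qquad\text{if }\Omega'\Subset\Omega\text{ and }\gamma+2s\notin\mathbb N, \tag{1.4}
$$
$$
\|u/d^s\|_{C^{\beta}(\overline\Omega)}\le C\,\|f\|_{C^\gamma(\overline\Omega)}\qquad\text{if }0<\beta<s+\frac\gamma2. \tag{1.5}
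$$
*The constants depend on $\mu$ only through $\lambda$. In particular, if $f\in C^\infty(\overline\Omega)$, then $u/d^s\in C^\infty(\overline\Omega)$.*

To our knowledge, the best previous results for general $\mu$ and smooth data were $u/d^s\in C^{s-\varepsilon}(\overline\Omega)$, by Ros-Oton and Serra [RS], and $u\in C^{1+3s-\varepsilon}_{\rm loc}(\Omega)$ in convex domains [RV]. For $s\le1/3$ these do not give two interior derivatives, even for $(-\partial_1^2)^s+(-\partial_2^2)^s$. The higher order estimates in [DSV, G, AR, AG, RS, FR] need regularity of the kernel, or else regularity of $u$ in all of $\mathbb R^n$. Solutions of (1.3) are in general only $C^s$ across $\partial\Omega$.

The smoothness statement does not depend on the maximum principle. For a real, even $a\in L^\infty(S^{n-1})$, let $L_a$ be the Fourier multiplier with symbol $a(\xi/|\xi|)\,|\xi|^{2s}$. Functions in $d^sC^\infty(\overline\Omega)$ are always extended by zero.

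**Theorem 1.2** (Boundary regularity for continuous symbols). *Let $\Omega$ be strictly convex, and let $a$ be even, positive and continuous. Then $u\mapsto (L_au)|_\Omega$ is a bijection from $d^sC^\infty(\overline\Omega)$ onto $C^\infty(\overline\Omega)$. Moreover, for every $m\in\mathbb N$,*
$$
\|u/d^s\|_{C^m(\overline\Omega)}\le C\,\|L_au\|_{C^{2m+n+3}(\overline\Omega)}.
$$

Thus, in strictly convex domains, Grubb's theorem holds without any differentiability of the symbol. Symbols outside the class (1.1) arise naturally in the obstacle problem.

**Corollary 1.3.** *Let $L$ be a stable operator and $\varphi\in C_c^\infty(\mathbb R^n)$. Let $u$ minimize the energy of $L$ among the functions in $\dot H^s(\mathbb R^n)$ which lie above $\varphi$. If the contact set is the closure of a smooth, strictly convex domain $\Omega$, then $Lu\in d^{1-s}C^\infty(\overline\Omega)$.*

Here the smoothness of the free boundary is a hypothesis; we do not prove it.

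Finally, neither the assumption on the domain nor the factor $1/2$ in (1.5) can be removed.

**Theorem 1.4** (Optimality).

(i) *Suppose that, for every stable operator, the solution of (1.3) with $f=1$ satisfies $u/d^s\in C^\infty(\overline\Omega)$. Then $\Omega$ is strictly convex.*

(ii) *Let $\Omega$ be the unit ball. If the inequality in (1.5) holds for a pair $(\beta,\gamma)$ and all stable operators, with a constant depending on $\mu$ only through $\lambda$, then $\beta\le\gamma/2+C(n)$.*

For smooth kernels the boundary exponent is $s+\gamma$, so (ii) describes a different behavior. We do not claim that the additive term $s$ in (1.5) is optimal.

The idea of the proof is to measure the frequency of $u/d^s$ by its degree in an expansion in orthogonal polynomials. By strict convexity, each $(-\partial_\theta^2)^s$ is essentially a function of a first order system with smooth coefficients. This system commutes with the degree up to an error that we can absorb, uniformly in $\theta$. We therefore never differentiate with respect to $\theta$.

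Several ingredients have precedents. The action of the fractional Laplacian on weighted polynomials in balls and ellipsoids was computed in [D, AJS]. Norms defined by orthogonal polynomials were used on intervals in [ABBM], and for the X-ray transform on disks in [M]. Section 4 starts from the Gegenbauer expansion of the Radon transform on the ball [L]. Conjugating an energy inequality by a weight goes back at least to [K, CT].

The paper is arranged as follows. Section 2 collects some facts on polynomials. Sections 3 and 4 analyze the energy along chords and along hyperplane sections. Theorems 1.1 and 1.2 and Corollary 1.3 are proved in Section 5, and Theorem 1.4 in Section 6. Two auxiliary lemmata are proved in the appendices.

## 2. Some remarks on orthogonal polynomials

We begin with a classical identity.

**Lemma 2.1.** *Let $\alpha>0$, and let $e_j$ be the orthonormal polynomials on $(-1,1)$ for the weight $(1-t^2)^\alpha$. Set $E_j:=\Gamma(j+2\alpha+1)/j!$. If $G=\sum G_je_j$ with $\sum E_jG_j^2<\infty$, and $U:=(1-t^2)_+^\alpha G$, then*
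$$
\frac1{2\pi}\int_{\mathbb R}|r|^{2\alpha}|\widehat U(r)|^2\,dr=\sum_jE_jG_j^2 .
$$

*Proof.* Let $\nu:=\alpha+1/2$. By Gegenbauer's integral [W, §3.32], the Fourier transform of $(1-t^2)_+^\alpha e_j$ has the parity of $j$, and for $r>0$ it equals
$$
(-i)^j\sqrt{2\pi(j+\nu)E_j}\;r^{-\nu}J_{j+\nu}(r).
$$
If $j-l$ is even, then $\int_0^\infty J_{j+\nu}J_{l+\nu}\,dr/r=\delta_{jl}/(2j+2\nu)$, see [W, §13.41]. This proves the claim for finite sums. In general the partial sums of $U$ converge in $L^1$, and we pass to the limit. ∎

Let $B$ be the unit ball and $w(y):=1-|y|^2$. Set
$$
H_0:=L^2(B,w^s),\qquad H_1:=L^2(B,w^{s+1}),\qquad H:=H_0\oplus H_1 .
$$
We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ in all three spaces, and complexify them when needed. Let $\mathcal P_j$ be the polynomials of degree at most $j$. In each space, let $\Pi_j$ be the orthogonal projection onto $\mathcal P_j\ominus\mathcal P_{j-1}$, and set
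$$
\Lambda:=\sum_{j\ge0}(1+j)\,\Pi_j .
$$

We will use Jackson's inequality
$$
\inf_{p\in\mathcal P_j}\|f-p\|_{L^\infty(B)}\le C(1+j)^{-\gamma}\|f\|_{C^\gamma(\overline B)}. \tag{2.1}
$$
We will also use the inequalities of Markov and Bernstein: for $p\in\mathcal P_j$ and $B'\Subset B$,
$$
\|p\|_{C^m(\overline B)}\le C(1+j)^{2m}\|p\|_{L^\infty(B)},\qquad \|p\|_{C^m(B')}\le C(1+j)^{m}\|p\|_{L^\infty(B)}. \tag{2.2}
$$
By the first of these, $|p|$ exceeds half its maximum on a ball of radius $c(1+j)^{-2}$ contained in $B$. So $\|p\|_{L^\infty(B)}\le C(1+j)^{n+1}\|p\|_{H_0}$. Summing over $j$, we obtain in $H_0$
$$
\|g\|_{C^m(\overline B)}\le C\|\Lambda^{2m+n+2}g\|,\quad \|g\|_{C^m(B')}\le C\|\Lambda^{m+n+2}g\|,\quad \|\Lambda^kg\|\le C\|g\|_{C^{k+1}(\overline B)}. \tag{2.3}
$$
Similar bounds hold in $H_1$. In both spaces, the norms $\|\Lambda^kg\|$ therefore define $C^\infty(\overline B)$ and its topology.

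We say that a continuous linear map $T$ on smooth functions, or on pairs of them, has *order* $r$ if
$$
\|\Pi_iT\Pi_j\|\le C_K(1+j)^r(1+|i-j|)^{-K}\qquad\text{for all }K .
$$
Orders add under composition and are preserved by formal adjoints. By Schur's test, maps of order $0$ are bounded.

A *$\kappa$-weight* is an operator $M=\sum m_j\Pi_j$, where the sequence $m_j>0$ is eventually constant and
$$
|\log m_i-\log m_j|\le\kappa\,|\log(1+i)-\log(1+j)| .
$$
Its inverse is a $\kappa$-weight too. On any fixed $\mathcal P_N$, the operator $\Lambda^k$ agrees with a $k$-weight.

**Lemma 2.2.** (i) *Multiplication by a function in $C^\infty(\overline B)$ has order $0$ in $H_0$ and in $H_1$. Each derivative $\partial_l:H_0\to H_1$ has order $1$.*

(ii) *If $T$ has order $r$ and $M$ is a $\kappa$-weight, then $MTM^{-1}-T$ has order $r-1$. The constants depend on $M$ only through $\kappa$.*

*Proof.* (i) If $\deg p<|i-j|$, then $\Pi_i\,c\,\Pi_j=\Pi_i(c-p)\Pi_j$. So the first claim follows from (2.1).

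The operator $\partial_l$ lowers the degree by one. Its adjoint $-w\partial_l+2(s+1)y_l$ raises it by at most one. Hence $\Pi_i\partial_l\Pi_j=0$ unless $i=j-1$. On each chord parallel to the $l$-th axis, $-w^{-s}\partial_l(w^{s+1}\partial_l)$ is the Gegenbauer operator, with eigenvalue $i(i+2s+1)$ in degree $i$. Thus $\|\partial_lp\|_{H_1}^2\le j(j+2s+1)\|p\|_{H_0}^2$ for $p\in\mathcal P_j$.

(ii) The blocks of $MTM^{-1}-T$ are $(m_i/m_j-1)\Pi_iT\Pi_j$. From $|e^x-1|\le|x|e^{|x|}$ we get
$$
\Big|\frac{m_i}{m_j}-1\Big|\le\kappa\,\frac{(1+|i-j|)^{\kappa+2}}{1+j}. \qquad ∎
$$

Finally, a change of variables multiplies the degree by at most a constant, up to a negligible error. The proof is in Appendix B.

**Lemma 2.3.** *Let $\Theta$ be a smooth diffeomorphism of $\overline B$ and let $c\in C^\infty(\overline B)$. There exists $C_1\ge1$ such that, in $H_0$ and for every $K$,*
$$
\|\Pi_j(c\cdot p\circ\Theta)\|\le C_K\,j^{-K}\|p\|\qquad\text{if }p\in\mathcal P_m\text{ and }j\ge C_1(1+m).
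$$
*The constants are uniform if $\Theta$ and $c$ depend smoothly on a parameter in a compact manifold.*

## 3. The role of the chords

In Sections 3, 4 and 5, the domain $\Omega$ is strictly convex. This enters through the following fact, proved in Appendix A.

**Lemma 3.1.** (i) *Let $q_\theta(x)$ be the product of the distances from $x\in\Omega$ to the two ends of the chord through $x$ with direction $\theta$. Then $q_\theta(x)/d(x)$ extends to a smooth positive function on $\overline\Omega\times S^{n-1}$.*

(ii) *For $\omega\in S^{n-1}$, let $t_\omega(x)=(x\cdot\omega-c_\omega)/R_\omega$, with $R_\omega>0$, map $\overline\Omega$ onto $[-1,1]$. There are diffeomorphisms $\Psi_\omega:\overline\Omega\to\overline B$, smooth in $(x,\omega)$, such that $\Psi_\omega(x)\cdot\omega=t_\omega(x)$.*

We fix one of these diffeomorphisms, call it $\Psi$, and use it to identify functions on $\Omega$ with functions on $B$. In particular, a "polynomial" on $\Omega$ is a polynomial in $\Psi(x)$. Then $H_i=L^2(\Omega,\sigma_i)$, where
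$$
\sigma=\sigma_0:=(w\circ\Psi)^s|\det D\Psi|,\qquad\sigma_1:=(w\circ\Psi)\,\sigma .
$$
Notice that $\sigma/d^s$ is smooth and positive on $\overline\Omega$. We extend $\sigma$ by zero and look for solutions of the form $u=\sigma g$. Accordingly, we set
$$
Q_a(g,h):=(2\pi)^{-n}\int_{\mathbb R^n} a(\xi/|\xi|)\,|\xi|^{2s}\,\widehat{\sigma g}\;\overline{\widehat{\sigma h}}\,d\xi,\qquad [g]^2:=Q_1(g,g).
$$
We write $Q_\theta$ for $Q_a$ when $a(\omega)=|\theta\cdot\omega|^{2s}$. Then $Q_\theta(g,g)\le[g]^2$, and $[g]^2$ is comparable to the sum of $Q_\theta(g,g)$ over the coordinate directions.

Let $\zeta_0(t):=\min\{t^{-1-2s},t^{-4}\}$, so that $\int_0^\infty t^2\zeta_0\,dt<\infty$. The next lemma is the core of the paper.

**Lemma 3.2.** *For each $\theta$ there are bounded operators $S_t:H_0\to H$, $t>0$, and a function $\zeta$ with $|\zeta|\le C\zeta_0$, with the following properties. For smooth $g$ and $h$,*
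$$
Q_\theta(g,h)=\int_0^\infty\langle S_tg,S_th\rangle\,\zeta\,dt,\qquad Q_\theta(g,g)\asymp\int_0^\infty\|S_tg\|^2\zeta_0\,dt, \tag{3.1}
$$
$$
c\,\|g\|^2\le Q_\theta(g,g)\le C\|\Lambda g\|^2 . \tag{3.2}
$$
*For every $\kappa$-weight $M$,*
$$
\|MS_tM^{-1}-S_t\|\le C_\kappa\,t . \tag{3.3}
$$
*The constants do not depend on $\theta$.*

*Proof.* **Step 1: a first order system.** Let $q:=q_\theta$, $\nu:=s+1/2$ and $b_i:=(\sigma_i/q^{s+i})^{1/2}$. By Lemma 3.1(i), $b_0$ and $b_1$ are smooth and positive, uniformly in $\theta$. Multiplication by $b_i$ is unitary from $H_i$ onto $L^2(\Omega,q^{s+i})$. Define
$$
Xg:=b_1^{-1}\partial_\theta(b_0g),\qquad X^*h:=-b_0^{-1}q^{-s}\partial_\theta(q^{s+1}b_1h),\qquad D:=\begin{pmatrix}\nu&X^*\\X&-\nu\end{pmatrix}.
$$
By Lemma 2.2, $D$ has order $1$.

On a chord of length $2R$ we have $q=R^2-r^2$, where $r$ is the signed distance from the midpoint. Let $e_j^i$ be the orthonormal polynomials for $q^{s+i}\,dr$. They satisfy
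$$
\partial_re^0_j=\sqrt{j(j+2\nu)}\;e^1_{j-1},
$$
and the coefficient does not depend on $R$. After conjugation by $b_0\oplus b_1$, the operator $D$ therefore splits on each chord into the $1\times1$ block $\nu$ and $2\times2$ blocks with eigenvalues $\pm(j+\nu)$. In particular, $D^2e_j^0=(j+\nu)^2e_j^0$.

This decomposition defines $D$ as a self-adjoint operator in $H$, with spectrum in $\pm(\nu+\mathbb N)$. Since $q^{s+1}$ vanishes at the ends of each chord, an integration by parts shows that smooth pairs lie in the domain of $D$, and that $D$ acts on them by the formula above.

**Step 2: representation of the energy.** Let $\phi$ be a smooth even function, vanishing near $0$, with
$$
\phi(\tau)=\frac{\Gamma(\tau+\nu)}{\Gamma(\tau+1-\nu)}\qquad\text{for }\tau\ge\tfrac12 .
$$
Then $\phi(j+\nu)=\Gamma(j+2s+1)/j!$. We write $\sigma g=q^s\,b_0\,(b_0g)$ and apply Lemma 2.1, with $\alpha=s$, on each chord. Both sides scale like $R^{2s+1}$, and we find
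$$
Q_\theta(g,h)=\langle\phi(D)\,b_0g,\;b_0h\rangle . \tag{3.4}
$$
On the spectrum of $D$ we have $c\le\phi(\tau)\asymp|\tau|^{2s}\le C\tau^2$. This gives (3.2).

By Stirling's formula, $|\phi^{(m)}(\tau)|\le C_m(1+|\tau|)^{2s-m}$. Split $\phi$ into even dyadic pieces $\phi_l$, $l\ge0$. Each vanishes at $0$, so that
$$
\phi_l(\tau)=-\int_0^\infty|1-e^{it\tau}|^2\,\check\phi_l(t)\,dt,\qquad|\check\phi_l(t)|\le C\,2^{l(1+2s)}(1+2^lt)^{-4}.
$$
Summing in $l$, we obtain $\phi(\tau)=\int_0^\infty|1-e^{it\tau}|^2\zeta\,dt$ with $|\zeta|\le C\zeta_0$. Also, $\int_0^\infty|1-e^{it\tau}|^2\zeta_0\,dt\asymp|\tau|^{2s}$ for $|\tau|\ge1/2$. Hence (3.1) follows from (3.4), with
$$
S_t:=(1-e^{itD})\,b_0 .
$$

**Step 3: conjugation.** The weight $M$ differs from a multiple of the identity by an operator of finite rank with smooth range. So it preserves the domain of $D$. By Lemma 2.2(ii), $MDM^{-1}-D$ is bounded by $C_\kappa$. For $W(t):=Me^{itD}M^{-1}$, Duhamel's formula then gives
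$$
\|W(t)-e^{itD}\|\le C_\kappa|t|\qquad\text{for }|t|\le2\pi. \tag{3.5}
$$
By the location of the spectrum of $D$,
$$
W(t+2\pi)+W(t-2\pi)=2\cos(2\pi\nu)\,W(t).
$$
Solutions of this recurrence grow at most linearly, so (3.5) holds for all $t$. Finally,
$$
MS_tM^{-1}-S_t=\big(e^{itD}-W(t)\big)Mb_0M^{-1}+(1-e^{itD})\big(Mb_0M^{-1}-b_0\big).
$$
The first term is bounded by $C_\kappa t$. The second is bounded by $t\,\|D(Mb_0M^{-1}-b_0)\|\le C_\kappa t$, because $Mb_0M^{-1}-b_0$ has order $-1$. ∎

As a first consequence, each $Q_\theta$ is invariant under conjugation by $\Lambda^k$, up to a lower order term.

**Corollary 3.3.** *For every $k\in\mathbb N$, every $\theta$ and every polynomial $v$,*
$$
\big|Q_\theta(\Lambda^{-k}v,\Lambda^kv)-Q_\theta(v,v)\big|\le C_k\,\|v\|\,[v].
$$

*Proof.* Let $M$ be a $k$-weight equal to $\Lambda^k$ up to the degree of $v$. Since $M$ is self-adjoint,
$$
\langle S_tM^{-1}v,\,S_tMv\rangle=\langle MS_tM^{-1}v,\,M^{-1}S_tMv\rangle .
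$$
By (3.3), this differs from $\|S_tv\|^2$ by at most $C_k\big(t\|v\|\,\|S_tv\|+t^2\|v\|^2\big)$. We integrate against $\zeta$, and use the Cauchy–Schwarz inequality, (3.1) and (3.2). ∎

The second consequence is a Littlewood–Paley inequality.

**Corollary 3.4.** *Let $\psi$ be Lipschitz and supported in $[-1,1]$, and set $\psi_l:=\psi(\log_2\Lambda-l)$. Then, for every polynomial $v$,*
$$
\sum_{l\ge0}[\psi_lv]^2\le C_\psi\,[v]^2 .
$$

*Proof.* Given signs $\epsilon_l=\pm1$, let $M:=1+2\|\psi\|_{L^\infty}+\sum\epsilon_l\psi_l$, where the sum runs over the finitely many $l$ with $\psi_lv\ne0$. This is a $\kappa$-weight, and $\kappa$ and $\|M\|$ are bounded in terms of $\psi$ only. By (3.3),
$$
\|S_tMv\|\le\|MS_tv\|+Ct\|Mv\|\le C\big(\|S_tv\|+t\|v\|\big).
$$
Then (3.1) and (3.2), for the coordinate directions, give $[Mv]\le C[v]$. Hence $[\sum\epsilon_l\psi_lv]^2\le C[v]^2$, and we average over the signs. ∎

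## 4. The role of the hyperplane sections

Corollary 3.3 suffices for stable operators. To reach continuous symbols, we need a bound which involves only $\|a\|_{L^\infty}$.

**Lemma 4.1.** *There exists $C_2$ with the following property. Let $g=\Pi_ig$ and $h=\Pi_jh$, with $1+j\ge C_2(1+i)$. Then, for every even $a\in L^\infty(S^{n-1})$ and every $K$,*
$$
|Q_a(g,h)|\le C_K(1+j)^{-K}\,\|a\|_{L^\infty}\|g\|\,\|h\| .
$$

*Proof.* We may assume $\|g\|=\|h\|=1$. Take $e_m$ and $E_m$ as in Lemma 2.1, with $\alpha:=s+(n-1)/2$. Set
$$
p_m(y):=e_m(y\cdot\omega),\qquad\Theta:=\Psi_\omega\circ\Psi^{-1}.
$$
For $p\in\mathcal P_l$, the integral of $w^sp$ over $B\cap\{y\cdot\omega=t\}$ is $(1-t^2)^\alpha$ times a polynomial of degree at most $l$. Hence $p_m=\Pi_mp_m$, and $\|p_m\|$ depends only on $n$ and $s$. Define
$$
G_m(g,\omega):=\int_\Omega\sigma g\;e_m(t_\omega)\,dx=\langle g,\,p_m\circ\Theta\rangle=\langle c\cdot g\circ\Theta^{-1},\,p_m\rangle ,
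$$
where $c:=(w\circ\Theta^{-1}/w)^s|\det D\Theta^{-1}|$ is smooth. We have $|G_m(g,\omega)|\le C$, and the same holds for $h$. By Lemma 2.3, uniformly in $\omega$,
$$
|G_m(h,\omega)|\le C_Kj^{-K}\ \text{ if }j\ge C_1(1+m),\qquad|G_m(g,\omega)|\le C_Km^{-K}\ \text{ if }m\ge C_1(1+i). \tag{4.1}
$$
Likewise, $G_m(h,\omega)$ decays rapidly as $m\to\infty$.

The image of the measure $\sigma g\,dx$ under $t_\omega$ has density $(1-t^2)_+^\alpha\sum_m G_m(g,\omega)e_m$. Since $a$ is even, polar coordinates and Lemma 2.1 give
$$
Q_a(g,h)=\frac1{2(2\pi)^{n-1}}\int_{S^{n-1}}\frac{a(\omega)}{R_\omega^{\,n+2s}}\sum_mE_m\,G_m(g,\omega)\,G_m(h,\omega)\,d\omega .
$$
If $C_2$ is large, every $m$ falls in one of two cases. Either $j\ge C_1(1+m)$, or both $m\ge C_1(1+i)$ and $m\ge j/(2C_1)$. Since $E_m\le C(1+m)^{n+1}$, the claim follows from (4.1). ∎

**Proposition 4.2.** *Let $a\in L^\infty(S^{n-1})$ be even and let $k\in\mathbb N$. For every polynomial $v$,*
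$$
|Q_a(\Lambda^{-k}v,\Lambda^kv)|\le C_k\|a\|_{L^\infty}[v]^2 . \tag{4.2}
$$
*Moreover, if $g\in C^\infty(\overline\Omega)$, then $A_ag:=L_a(\sigma g)|_\Omega$ belongs to $C^\infty(\overline\Omega)$, and*
$$
\|\Lambda^kA_ag\|\le C_k\|a\|_{L^\infty}\|\Lambda^{k+4}g\| . \tag{4.3}
$$

*Proof.* Assume $\|a\|_{L^\infty}=1$. Let $\psi(x):=(1-|x|)_+$ and $\psi^\pm(x):=2^{\pm kx}\psi(x)$. Since $\sum_l\psi_l=1$,
$$
Q_a(\Lambda^{-k}v,\Lambda^kv)=\sum_{l,l'\ge0}2^{k(l'-l)}\,Q_a(\psi^-_lv,\psi^+_{l'}v).
$$
Fix $l_0$ with $2^{l_0-1}\ge C_2$. For $|l-l'|\le l_0$ we use $|Q_a(g,h)|\le[g][h]$ and Corollary 3.4; these terms contribute at most $C_k[v]^2$. By Lemma 4.1, the other terms contribute at most
$$
C_{k,K}\sum_{i,j}(2+i+j)^{k-K}\|\Pi_iv\|\,\|\Pi_jv\|\le C_k\|v\|^2,
$$
if $K$ is large. Together with (3.2), this proves (4.2).

Next, let $p=\Pi_jp$ with $\|p\|=1$. By Lemma 4.1 and (3.2),
$$
|Q_a(g,p)|\le C_K(1+j)^{1-K}\|g\|+C(1+j)\sum_{C_2(1+i)>1+j}(1+i)\|\Pi_ig\|\le\frac{C_k\|\Lambda^{k+4}g\|}{(1+j)^{k+3/2}} .
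$$
So there is a smooth $f$, with $\|\Lambda^kf\|\le C_k\|\Lambda^{k+4}g\|$ for all $k$, such that
$$
Q_a(g,p)=\langle f,p\rangle\qquad\text{for all polynomials }p. \tag{4.4}
$$
By (3.2), this identity extends to all $p\in C^\infty(\overline\Omega)$. Taking $p=\chi/\sigma$ with $\chi\in C_c^\infty(\Omega)$, we see that (4.4) implies $A_ag=f$. ∎

## 5. Schauder estimates for arbitrary stable operators

We can now solve the Dirichlet problem in the scale defined by $\Lambda$.

**Proposition 5.1.** *Let $a$ be even, positive and continuous, and let $f\in C^\infty(\overline\Omega)$. There is a unique $g\in C^\infty(\overline\Omega)$ with $A_ag=f$, and*
$$
\|\Lambda^kg\|\le C_k\|\Lambda^kf\|\qquad\text{for all }k\in\mathbb N. \tag{5.1}
$$
*If $L_a$ is a stable operator, then $C_k$ depends only on $n$, $s$, $\lambda$, $\Omega$ and $k$.*

*Proof.* Fix $\lambda>0$ with $a\ge\lambda$, so that $Q_a(v,v)\ge\lambda[v]^2$. This already gives uniqueness.

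**Step 1.** We claim that, for all polynomials $v$,
$$
Q_a(\Lambda^{-k}v,\Lambda^kv)\ge\frac\lambda2\,[v]^2-C\|v\|\,[v]. \tag{5.2}
$$
For a stable operator we have $Q_a=\int Q_\theta\,d\mu(\theta)$. So (5.2) follows from Corollary 3.3, with the stated dependence of the constant.

For a general $a$, we use the Funk–Hecke formula. If $Y$ is a spherical harmonic of degree $2l$, then
$$
\int_{S^{n-1}}|\theta\cdot\omega|^{2s}\,Y(\theta)\,d\theta=c_{n,s}\frac{(-1)^l\,\Gamma(l-s)}{\Gamma(l+s+n/2)}\,Y(\omega),\qquad c_{n,s}\ne0 .
$$
None of these multipliers vanishes. Hence the functions $\omega\mapsto|\theta\cdot\omega|^{2s}$ span a dense subspace of the even continuous functions.

Given $\eta>0$, choose a finite linear combination $a_\eta$ of them with $\|a-a_\eta\|_{L^\infty}\le\eta$. We apply Corollary 3.3 to $a_\eta$ and (4.2) to $a-a_\eta$, and get
$$
\big|Q_a(\Lambda^{-k}v,\Lambda^kv)-Q_a(v,v)\big|\le(C_k+1)\,\eta\,[v]^2+C_{k,\eta}\|v\|\,[v].
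$$
For small $\eta$, this proves (5.2).

**Step 2.** For every $\delta>0$ and all polynomials $v$,
$$
\|v\|\le\delta\,[v]+C_{k,\delta}\|\Lambda^{-k}v\| . \tag{5.3}
$$
To see this, let $u:=\sigma v$. The part of the Gagliardo seminorm of $u$ over $\Omega\times\Omega^c$ gives $\int_\Omega u^2d^{-2s}\le C[v]^2$. Therefore
$$
\|v\|^2\le C\int_\Omega u^2d^{-s}\le C\,[v]\,\|u\|_{L^2(\Omega)} .
$$
By Rellich's theorem, a sequence which is bounded for $[\,\cdot\,]$ is thus precompact in $H_0$. If (5.3) failed, we would obtain in the limit some $v\in H_0$ with $\|v\|=1$ and $\Lambda^{-k}v=0$, which is absurd.

**Step 3.** Let $g_N\in\mathcal P_N$ be defined by $Q_a(g_N,p)=\langle f,p\rangle$ for all $p\in\mathcal P_N$. Taking $p=g_N$ and using (3.2), we get $\|g_N\|\le C\|f\|$.

Now take $p=\Lambda^{2k}g_N$, and set $v:=\Lambda^kg_N$. By (5.2),
$$
\frac\lambda2\,[v]^2\le\|\Lambda^kf\|\,\|v\|+C\|v\|\,[v].
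$$
Hence $[v]\le C(\|\Lambda^kf\|+\|v\|)$. By (5.3), it follows that
$$
\|\Lambda^kg_N\|\le C\big(\|\Lambda^kf\|+\|g_N\|\big)\le C_k\|\Lambda^kf\|,
$$
uniformly in $N$. By (2.3), a subsequence of $g_N$ converges in $C^\infty(\overline\Omega)$. Its limit $g$ satisfies (5.1) and (4.4), and so $A_ag=f$. ∎

*Proof of Theorem 1.2.* Combine Propositions 4.2 and 5.1 with (2.3). ∎

To obtain the exponents in Theorem 1.1, we interpolate between (5.1) and the following results of [RS]. They hold for every stable operator, with constants depending on $\mu$ only through $\lambda$.

**(a)** The solution of (1.3) satisfies $\|u\|_{C^s(\mathbb R^n)}+\|u/d^s\|_{C^\alpha(\overline\Omega)}\le C\|f\|_{L^\infty(\Omega)}$ for every $\alpha\in(0,s)$.

**(b)** If $Lv=h$ in $B_{2r}$, $\gamma>0$ and $\gamma+2s\notin\mathbb N$, then $\|v\|_{C^{\gamma+2s}(B_r)}\le C\big(\|v\|_{C^\gamma(\mathbb R^n)}+\|h\|_{C^\gamma(B_{2r})}\big)$.

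We also use an elementary observation. Let $N\ge1$, and suppose that $\|h\|_{C^\alpha}\le A$ and $\|h\|_{C^m}\le C_mAN^{\varrho m+c}$ for all $m$, where $c$ does not depend on $m$. Interpolating with $m$ large, we find
$$
\|h\|_{C^\beta}\le C_\varepsilon\,A\,N^{\varrho(\beta-\alpha)+\varepsilon}\qquad\text{for all }\beta\ge\alpha\text{ and }\varepsilon>0. \tag{5.4}
$$

*Proof of Theorem 1.1.* Assume $\|f\|_{C^\gamma(\overline\Omega)}=1$. By (2.1), we can write $f=\sum_{l\ge0}f_l$ with $f_l\in\mathcal P_{2^l}$ and $\|f_l\|_{L^\infty}\le C2^{-l\gamma}$. Let $u_l=\sigma g_l$ be the solution with datum $f_l$. By (a), we have $u=\sum u_l$ and
$$
\|u_l\|_{C^s(\mathbb R^n)}+\|g_l\|_{C^\alpha(\overline\Omega)}\le C2^{-l\gamma}\qquad\text{for }\alpha<s.
$$
By (5.1) and (2.3), for every $m$ and every $\Omega'\Subset\Omega$,
$$
\|g_l\|_{C^m(\overline\Omega)}\le C2^{-l\gamma}\,2^{l(2m+n+2)},\qquad\|u_l\|_{C^m(\Omega')}\le C2^{-l\gamma}\,2^{l(m+n+2)} . \tag{5.5}
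$$
For $\beta\ge s$, estimate (5.4) then gives $\|g_l\|_{C^\beta(\overline\Omega)}\le C2^{l(2\beta-2\alpha+\varepsilon-\gamma)}$. If $\beta<s+\gamma/2$, this is summable for $\alpha$ close to $s$ and $\varepsilon$ small. This proves (1.5).

For (1.4), fix a ball $B_{2r}\Subset\Omega$, and let $\chi\in C_c^\infty(\Omega)$ equal $1$ near its closure. In $B_{2r}$, set
$$
T_l:=L\big((1-\chi)u_l\big)=f_l-L(\chi u_l).
$$
The first expression is an integral of translates of $(1-\chi)u_l$ against a finite measure. So $\|T_l\|_{C^s(B_{2r})}\le C2^{-l\gamma}$. The second expression, together with (2.2) and (5.5), gives
$$
\|T_l\|_{C^m(B_{2r})}\le\|f_l\|_{C^m(B_{2r})}+C\|\chi u_l\|_{C^{m+2}(\mathbb R^n)}\le C2^{-l\gamma}\,2^{l(m+n+4)} .
$$
We apply (5.4) with $\varrho=1$ and $\alpha=s$. It shows that $\sum T_l$ and $\sum\chi u_l$ converge in $C^\beta$ for every $\beta<\gamma+s$. In particular,
$$
\|\chi u\|_{C^\gamma(\mathbb R^n)}+\|L(\chi u)\|_{C^\gamma(B_{2r})}\le C .
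$$
Now (1.4) follows from (b), applied to $\chi u$, and a covering argument. ∎

*Proof of Corollary 1.3.* Write $L=L_a$, and let a subscript $h$ denote translation by $h$. Test the variational inequality for $u$ with $u_h-\varphi_h+\varphi$, and the one for $u_h$ with $u-\varphi+\varphi_h$. Adding the two, we get
$$
\|u_h-u\|_{\dot H^s}\le C\|\varphi_h-\varphi\|_{\dot H^s}.
$$
Hence $Lu\in\dot H^{-s}\cap\dot H^{1-s}\subset H^{1-s}$. This function is supported in $\overline\Omega$.

Let $P$ be the multiplier with symbol $|\xi|^{2-2s}/a(\xi/|\xi|)$. Then $P(Lu)=-\Delta u=-\Delta\varphi$ in $\Omega$. The claim follows from Theorem 1.2, with $1-s$ in place of $s$, and the uniqueness of weak solutions. ∎

## 6. Optimality of the results

*Proof of Theorem 1.4(i).* For a direction $\theta$, let $u$ solve (1.3) with $L=(-\Delta)^s+(-\partial_\theta^2)^s$ and $f=1$. By assumption, $u\in d^sC^\infty(\overline\Omega)$. In any smooth bounded domain, $(-\Delta)^s$ maps this space into $C^\infty(\overline\Omega)$, see [G]. Therefore
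$$
F:=(-\partial_\theta^2)^su\in C^\infty(\overline\Omega). \tag{6.1}
$$
Comparison with $c\,(r^2-|x-x_0|^2)_+^s$ in interior balls gives $u\ge c\,d^s$.

Suppose that $\theta$ is tangent to $\partial\Omega$ at some point. We take this point as the origin, and use coordinates $(t,\tau)$ in the plane spanned by $\theta$ and the inner normal. For $|t|,|\tau|\le\delta$,
$$
u(t,\tau)=(\tau-\psi(t))_+^s\,G(t,\tau),
$$
where $\psi$ and $G$ are smooth, $G>0$ and $\psi(0)=\psi'(0)=0$. We estimate $F(0,\tau)$ from the integral in (1.1), as $\tau\to0^+$.

Assume first that $\psi''(0)<0$. For $|t|\le\sqrt\tau$ we have $|\partial_t^2u|\le C\tau^{s-1}$, so this range contributes $O(1)$. For $t\ge\sqrt\tau$, the term $2u(0,\tau)$ also contributes $O(1)$. Since $u(\pm t,\tau)\ge ct^{2s}$ for $0<t\le\delta$, we find
$$
F(0,\tau)\le C-c\log(1/\tau),
$$
against (6.1). Thus the second fundamental form is nonnegative everywhere. Being connected, $\Omega$ is convex.

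Assume now that $\psi''(0)=0$. The tangent line meets $\overline\Omega$ in a boundary segment, possibly a point, on which the curvature in direction $\theta$ vanishes. Moving the origin to its right endpoint, we may suppose that
$$
0\le\psi(t)\le C|t|^3,\qquad\psi(t)>0\ \text{ for }t>0 .
$$
Let $r:=c\,\tau^{1/3}$ with $c$ small. For $|t|\le r$ we have $|\partial_t^2u|\le C\tau^sr^{-2}$. As $u\ge0$, it follows that
$$
F(0,\tau)\le C\tau^sr^{-2s}\le C\tau^{s/3}.
$$
On the other hand, $u(t,\tau)=0$ for $t\ge t_\tau$, where $t_\tau\to0$. Since $\psi\ge0$, for $0<t\le\delta$ we get
$$
2u(0,\tau)-u(t,\tau)-u(-t,\tau)\ge\tau^s\big(c\,\mathbf 1_{\{t\ge t_\tau\}}-Ct^2\big).
$$
By convexity, $u(t,\tau)\le C\tau^s$ for all $t$. Hence, for small $\tau$,
$$
F(0,\tau)\ge\tau^s\big(c\,t_\tau^{-2s}-C\big)\ge\tau^s .
$$
So $F(0,0)=0$ and $F$ is not Lipschitz, again against (6.1). ∎

*Proof of Theorem 1.4(ii).* In the ball we take $\Psi$ to be the identity. Set
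$$
A^0g:=(-\Delta)^s(w_+^sg),\qquad A^1g:=(-\partial_1^2)^s(w_+^sg).
$$
We first check that
$$
\|A^0g\|_{C^j(\overline B)}\le C\|g\|_{C^{j+n+8}(\overline B)} . \tag{6.2}
$$
Let $h_i$ be the harmonic function with boundary values $x_ig$. Then $w_+^{s-1}h_i$ is $s$-harmonic in $B$, being an integral of the Martin kernel of the ball [B]. Therefore $\partial_iA^0g=A^0T_ig$, where
$$
T_ig:=\partial_ig-2s\,\frac{x_ig-h_i}{w}.
$$
By the classical Schauder estimates, $T_i$ is bounded from $C^{j+1,1/2}$ to $C^{j,1/2}$. Also, $\|A^0g\|_{L^\infty}\le C\|g\|_{C^{n+7}}$, by (4.3) and (2.3). This gives (6.2).

Let $m:=\lfloor\beta\rfloor$, $l:=\lceil\gamma\rceil$ and $j:=m-n-8$. We may assume $j\ge1$. For large $N$, put $g_0:=\cos(Nx_1)$. Scaling on the chords gives
$$
A^1g_0(0,x')=\sum_{i\ge0}\frac{(-1)^ic_i}{(2i)!}\,N^{2i}(1-|x'|^2)^i,\qquad c_i:=(-\partial_t^2)^s\big[(1-t^2)_+^s\,t^{2i}\big](0).
$$
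For $i\ge1$ we have $c_i<0$, because $0$ is a global minimum of the function in brackets. Differentiating $j$ times in the normal direction at a boundary point $(0,x')$, we obtain $\|A^1g_0\|_{C^j(\overline B)}\ge cN^{2j}$.

Let $\varepsilon:=N^{-n-12}$, let $g_\varepsilon$ solve $(A^0+\varepsilon A^1)g_\varepsilon=A^0g_0$, and set $z:=g_\varepsilon-g_0$. Then
$$
(A^0+\varepsilon A^1)z=-\varepsilon A^1g_0 .
$$
By (2.3), (4.3) and (5.1), we have $\|A^1z\|_{C^j}\le C\varepsilon N^{2j+n+11}=CN^{2j-1}$. Using (6.2) and the assumed estimate, we conclude that
$$
c\,\varepsilon N^{2j}\le\|A^0z\|_{C^j}\le C\big(\|g_\varepsilon\|_{C^m}+\|g_0\|_{C^m}\big)\le C\|A^0g_0\|_{C^l}\le CN^{l+n+8}.
$$
Letting $N\to\infty$, we get $2m\le l+4n+36$. ∎

## Appendix A. Proof of Lemma 3.1

We can write $\Omega=\{\rho>0\}$, with $\rho\in C^\infty(\mathbb R^n)$ and $D^2\rho\le-cI$. For instance, if $0\in\Omega$, let $1-\rho$ be a regularized maximum of the squared gauge of $\Omega$ and $\varepsilon(1+|x|^2)$.

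(i) Let $z=z(x,\theta)$ be the maximum point of $\rho$ on the line $x+\mathbb R\theta$. It is smooth in $(x,\theta)$. By Taylor's formula and concavity,
$$
\rho(z+t\theta)=\rho(z)-\tau(t)^2,
$$
where $\tau$ is an increasing diffeomorphism of $\mathbb R$ that depends smoothly on $(x,\theta)$. Let $T$ be its inverse and let $r:=\sqrt{\rho(z)}$.

The ends of the chord correspond to $t=T(\pm r)$. If $x$ corresponds to $t=T(\tau)$, then $\rho(x)=r^2-\tau^2$, and
$$
\frac{q_\theta(x)}{\rho(x)}=\frac{T(r)-T(\tau)}{r-\tau}\cdot\frac{T(\tau)-T(-r)}{\tau+r}.
$$
Regarded as a function of an independent variable $r$, the right-hand side is smooth, positive and even. By Whitney's theorem on even functions, it is a smooth function of $r^2=\rho(z)$ and of the remaining variables. This proves (i).

(ii) Let $x_\pm$ be the boundary points with outer normal $\pm\omega$. They are smooth in $\omega$. The invertible affine map
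$$
Ax:=t_\omega(x)\,\omega+x-\frac{x_++x_-}2-t_\omega(x)\,\frac{x_+-x_-}2
$$
satisfies $Ax\cdot\omega=t_\omega(x)$ and $Ax_\pm=\pm\omega$. For $\tau\in[0,1]$, let
$$
\rho_\tau:=(1-\tau)\,\rho\circ A^{-1}+\tau w .
$$
These functions are uniformly concave. They vanish at $\pm\omega$, where their gradients are nonzero and parallel to $\omega$.

Let $\nabla'$ be the gradient along $\omega^\perp$. By strict convexity, the map $(\rho_\tau,\nabla'\rho_\tau)$ vanishes only at $\pm\omega$, and its differential is invertible there. Also, $\partial_\tau\rho_\tau$ vanishes at $\pm\omega$. By Hadamard's lemma and a partition of unity in $(x,\tau,\omega)$, there are a smooth function $c$ and a smooth vector field $Y\perp\omega$ such that
$$
\partial_\tau\rho_\tau+Y\cdot\nabla\rho_\tau=c\,\rho_\tau .
$$
The flow of $Y$ therefore preserves $x\cdot\omega$ and carries $\{\rho_0\ge0\}$ onto $\{\rho_\tau\ge0\}$. We take $\Psi_\omega$ to be $A$ followed by the flow up to time $1$. ∎

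## Appendix B. Proof of Lemma 2.3

We regard functions on $\overline B$ as functions on $S^n=\{(y,z):z^2=w(y)\}$ which are even in $z$. The map $\Theta$ lifts to the smooth map of $S^n$
$$
(y,z)\longmapsto\Big(\Theta(y),\;z\sqrt{w(\Theta(y))/w(y)}\Big).
$$
Cover $S^n$ by finitely many charts given by rotated spherical angles. In each chart, $p$ is a trigonometric polynomial of degree at most $m$ in each angle. Its coefficients are bounded by $\|p\|_{L^\infty(B)}\le C(1+m)^{n+1}\|p\|$.

By a partition of unity, $F:=c\cdot p\circ\Theta$ is thus a combination, with such coefficients, of $O((1+m)^n)$ functions $\chi e^{i\mathbf k\cdot\Phi}$. Here $|\mathbf k|\le nm$, and the smooth pairs $(\chi,\Phi)$ belong to a fixed finite list.

Let $Y$ be a spherical harmonic on $S^n$ of degree $l\ge C_1(1+m)$, with unit $L^2$ norm. Set
$$
h:=\big(l(l+n-1)\big)^{-1/2},\qquad\phi:=h\,\mathbf k\cdot\Phi .
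$$
If $C_1$ is large, then $|\nabla\phi|\le1/2$, and all the derivatives of $\phi$ are bounded uniformly. With $\chi_1:=\chi/(1-|\nabla\phi|^2)$, we have
$$
(1+h^2\Delta_{S^n})\big(\chi_1e^{i\phi/h}\big)=(\chi+h\chi_2)\,e^{i\phi/h},
$$
where $\chi_2$ is supported in the support of $\chi$ and has uniformly bounded derivatives. Since $(1+h^2\Delta_{S^n})Y=0$,
$$
\int_{S^n}Y\chi\,e^{i\phi/h}=-h\int_{S^n}Y\chi_2\,e^{i\phi/h}.
$$
Iterating, we obtain $|\int_{S^n}FY|\le C_K\,l^{-K}\|p\|$ for every $K$.

Let $P$ be the projection of $F$ onto the spherical harmonics of degree less than $j$. It is even in $z$, so it is a polynomial in $y$ of degree less than $j$. The surface measure of $S^n$ projects to $2w^{-1/2}dy\ge w^s\,dy$. Therefore, after renaming $K$,
$$
\|\Pi_jF\|\le\|F-P\|_{H_0}\le\|F-P\|_{L^2(S^n)}\le C_K\,j^{-K}\|p\| . \qquad ∎
$$

## References

[ABBM] G. Acosta, J. P. Borthagaray, O. Bruno, M. Maas, *Regularity theory and high order numerical methods for the (1D)-fractional Laplacian*, Math. Comp. 87 (2018).

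[AG] H. Abels, G. Grubb, *Fractional-order operators on nonsmooth domains*, J. Lond. Math. Soc. 107 (2023).

[AJS] N. Abatangelo, S. Jarohs, A. Saldaña, *Fractional Laplacians on ellipsoids*, Math. Eng. 3 (2021).

[AR] N. Abatangelo, X. Ros-Oton, *Obstacle problems for integro-differential operators: higher regularity of free boundaries*, Adv. Math. 360 (2020).

[B] K. Bogdan, *Representation of α-harmonic functions in Lipschitz domains*, Hiroshima Math. J. 29 (1999).

[CT] J. M. Combes, L. Thomas, *Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators*, Comm. Math. Phys. 34 (1973).

[D] B. Dyda, *Fractional calculus for power functions and eigenvalues of the fractional Laplacian*, Fract. Calc. Appl. Anal. 15 (2012).

[DSV] S. Dipierro, O. Savin, E. Valdinoci, *Definition of fractional Laplacian for functions with polynomial growth*, Rev. Mat. Iberoam. 35 (2019).

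[FR] X. Fernández-Real, X. Ros-Oton, *Schauder and Cordes–Nirenberg estimates for nonlocal elliptic equations with singular kernels*, arXiv:2308.11383.

[G] G. Grubb, *Fractional Laplacians on domains, a development of Hörmander's theory of μ-transmission pseudodifferential operators*, Adv. Math. 268 (2015).

[K] J. J. Kohn, *Pseudo-differential operators and hypoellipticity*, Proc. Sympos. Pure Math. 23 (1973).

[L] A. K. Louis, *Orthogonal function series expansions and the null space of the Radon transform*, SIAM J. Math. Anal. 15 (1984).

[M] F. Monard, *Functional relations, sharp mapping properties, and regularization of the X-ray transform on disks of constant curvature*, SIAM J. Math. Anal. 52 (2020).

[RS] X. Ros-Oton, J. Serra, *Regularity theory for general stable operators*, J. Differential Equations 260 (2016).

[RV] X. Ros-Oton, E. Valdinoci, *The Dirichlet problem for nonlocal operators with singular kernels: convex and nonconvex domains*, Adv. Math. 288 (2016).

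[W] G. N. Watson, *A Treatise on the Theory of Bessel Functions*, 2nd ed., Cambridge University Press, 1944.
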